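# A connecting lemma for noninvertible maps and Conley's decomposition of generic hybrid systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conley's decomposition of a dynamical system is defined by trajectories with small errors. We prove that for a $C^1$-generic self-map of a closed manifold, invertible or not, true trajectories define the same decomposition. In particular, the chain recurrent set is the closure of the periodic points, and the $\omega$-limit set of a generic point is a terminal chain class. The same holds for smooth hybrid systems whose executions return to the guard and whose resets are generic. The main step is a $C^1$ connecting lemma for noninvertible maps, both in Hayashi's local form and in the form of Bonatti and Crovisier for pseudo-orbits. This answers a question of Crovisier. Critical points are allowed, under a hypothesis that is generic and is automatic for local diffeomorphisms.

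## 1. Introduction

The following two theorems say that a Conley decomposition exists and, for invertible systems, what it means.

**Theorem** (Kvalheim, Gustafson and Koditschek [KGK]). *A compact deterministic metric hybrid system with a trapping guard, all of whose maximal executions are infinite or Zeno, has a Conley decomposition and a complete Lyapunov function.*

**Theorem** (Bonatti and Crovisier [BC]). *For a $C^1$-generic diffeomorphism of a closed manifold, two points are joined by chains with arbitrarily small errors if and only if true orbits join all their neighborhoods. The chain recurrent set is the closure of the periodic points.*

In applications, the chain recurrent set of the first theorem is read as the steady state behavior of the system. Its definition, however, involves only executions with errors, and a chain recurrent point may be far from every recurrent execution (Example 1). One would like to know that typically this does not happen. For a model of locomotion, this would mean that the steady states are the periodic gaits and their limits.

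The second theorem is a statement of this kind, but it requires invertibility, and reset maps are often not injective. Its proof rests on Hayashi's connecting lemma [Ha], which has had no counterpart for noninvertible maps. Crovisier asked whether one exists [Cr, Question 2.12].

### 1.1. Contributions and organization of the paper

We prove the connecting lemma for noninvertible maps in every dimension, for a single jump (Theorem 1) and for arbitrary chains (Theorem 2). We deduce the Bonatti–Crovisier theorem for generic maps (Theorem 3) and for a class of generic hybrid systems (Theorem 4).

The proofs for diffeomorphisms use a tiling whose shape is adapted to the derivative along one orbit segment. Under a noninvertible map, orbits reach a point along a tree of preimages, and different branches call for incompatible tiles. We use no tiling. Instead, we assign weights to the tree so that a jump can be spread into much smaller jumps along *every* branch. We then define an energy on chains and take a chain with the fewest points among those of small energy. Minimality forces each jump to have a bounded number of neighbors, and such a chain can be realized by a small perturbation.

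Definitions are in §2 and the main results in §3. Hybrid systems are treated in §4, examples in §5, and the proofs in §6.

### 1.2. Related work

Conley's theory [Co] has been extended to other classes of hybrid systems by Akin [Ak] and Goebel [Go], and a hybrid Conley index is constructed in [RK]. For impulsive flows with a generic impulse, Siqueira, Torres and Varandas [STV] show that periodic orbits are dense among the nonwandering points whose orbits meet the impulsive region.

Pugh's closing lemma [Pu] was extended to noninvertible maps by Wen [We1, We2] and Ikeda [Ik], and to generic maps by Rovella and Sambarino [RS]. These results concern nonwandering points. They neither join two given orbits nor close chains. For diffeomorphisms, the connecting lemma is due to Hayashi [Ha], with versions by Wen and Xia [WX] and Arnaud [Ar].

Several ideas below are borrowed. Spreading a jump along an orbit is Pugh's idea, and repeated shortcutting is Hayashi's. Lemma 4 adapts the last shortcutting step of [Ar, BC]. Lemma 5 is modeled on the transversality argument of [RS]. The passage from Theorem 2 to Theorem 3 follows [BC, MP]. The new ingredients are Lemmas 1–3.

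## 2. Preliminaries

Let $M$ be a closed Riemannian manifold of dimension $d\ge1$, not necessarily connected, and let $f\in C^1(M,M)$.

**Definition 1.** A *chain* is a sequence $x_0,\dots,x_n$ in $M$ with $n\ge1$. Its *jump* at $x_k$ is $\operatorname{dist}(f(x_{k-1}),x_k)$. We write $x\dashv y$ if there are chains from $x$ to $y$ with arbitrarily small jumps. The *chain recurrent set* is $R(f)=\{x:x\dashv x\}$. It is partitioned into *chain classes* by the relation "$x\dashv y$ and $y\dashv x$". A class is *terminal* if, whenever it contains $x$ and $x\dashv y$, it contains $y$.

**Definition 2.** We write $x\prec y$ if for all neighborhoods $U\ni x$ and $V\ni y$ there is $n\ge1$ with $f^n(U)\cap V\neq\varnothing$.

The relation $\dashv$ is closed and transitive, and contains $\prec$.

**Definition 3.** A point is *$N$-regular* if it lies outside the compact set $\bigcup_{k=1}^N f^k(\operatorname{Crit}f)$, where $\operatorname{Crit}f$ is the set on which $Df$ is singular.

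## 3. Main results

**Assumption 1.** For every $N$, every forward orbit of $f$ contains an $N$-regular point.

**Assumption 2.** Every periodic orbit of $f$ is hyperbolic.

Both assumptions hold on a residual subset of $C^1(M,M)$ (Lemma 5). For a local diffeomorphism every point is $N$-regular, so Assumption 1 is automatic.

**Theorem 1** (Connecting lemma). *Let $f$ satisfy Assumption 1, and let $\mathcal U$ be a $C^1$ neighborhood of $f$. There is $N$ such that, for every nonperiodic $N$-regular point $z$ and neighborhood $U$ of $z$, some neighborhood $V$ of $z$ has the following property.*

*If $f^a(x)\in V$ and $y\in f^b(V)$ for some $a\ge1$ and $b\ge0$, then there are $g\in\mathcal U$ and $n\geq1$ with $g^n(x)=y$. Moreover, $g=f$ outside $\bigcup_{k=1}^{N+1}f^{-k}(U)$.*

**Theorem 2** (Connecting lemma for chains). *Let $f$ satisfy Assumptions 1 and 2, and let $x\dashv y$. Every $C^1$ neighborhood of $f$ contains a map $g$ with $g^n(x)=y$ for some $n\ge1$.*

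**Theorem 3** (Conley's decomposition of a generic map). *For $f$ in a residual subset of $C^1(M,M)$:*

1. *the relations $\dashv$ and $\prec$ coincide;*
2. *$R(f)$ is the closure of the set of periodic points;*
3. *for $x$ in a residual subset of $M$, the set $\omega(x)$ is a terminal chain class.*

**Remark 1.** By part 1, every continuous $L$ with $L\circ f\le L$ is constant on each chain class. Thus no continuous Lyapunov function of a generic map gives a finer decomposition than Conley's. Part 3 is the noninvertible version of a conjecture of Hurley [Hu], proved for $C^1$ diffeomorphisms in [BC].

## 4. Applications

Let $\mathcal X$ be a compact smooth manifold with boundary, of dimension $d+1$, and let the *guard* $\mathcal G$ be a union of boundary components. Fix a smooth vector field that points strictly outward on $\mathcal G$ and strictly inward on the rest of the boundary. Assume that every trajectory reaches $\mathcal G$. Each *reset* $r\in C^1(\mathcal G,\operatorname{int}\mathcal X)$ then defines a hybrid system $H$ in the smooth exit-boundary guarded class of [KGK].

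An $(\epsilon,T)$-chain of $H$ is a sequence of at least two flow arcs. Each junction is a reset with error at most $\epsilon$, or a jump of size at most $\epsilon$ during flow. Jumps during flow occur at least $T$ after the start and at least $T$ apart. The *Conley relation* consists of the pairs joined by such chains for all $\epsilon,T>0$. It defines $R(H)$ and the chain classes as in §2.

**Theorem 4** (Conley's decomposition of a generic hybrid system). *For $r$ in a residual subset of $C^1(\mathcal G,\operatorname{int}\mathcal X)$:*

1. *$(x,y)$ is in the Conley relation if and only if executions with at least one reset join points arbitrarily near $x$ to points arbitrarily near $y$;*
2. *$R(H)$ is the closure of the union of the periodic executions;*
3. *for $x$ in a residual subset of $\mathcal X$, the set $\omega(x)$ is a terminal chain class.*

*Proof.* Every backward trajectory reaches the boundary, since otherwise the points of its $\alpha$-limit set would never reach $\mathcal G$. The flow therefore identifies $\mathcal X$ with $\mathcal G\times[0,1]$, and the first coordinate is the impact map $\rho:\mathcal X\to\mathcal G$. A reset is then a pair consisting of the return map $f=\rho\circ r\in C^1(\mathcal G,\mathcal G)$ and a function in $C^1(\mathcal G,(0,1))$. Hence Theorem 3 applies to $f$ for a residual set of resets.

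Let $\gamma(z)$ be the flow arc from $r(z)$ to $f(z)$. It depends continuously on $z$. We claim that $(x,y)$ is in the Conley relation if and only if
$$y\in\gamma(z)\ \text{ for some $z$ with }\ z=\rho(x)\ \text{ or }\ \rho(x)\dashv z.\tag{1}$$
For large $T$, an $(\epsilon,T)$-chain has no flow jump before its first reset, and at most one after each reset. Its reset points thus form a chain for $f$ from $\rho(x)$ with jumps $O(\epsilon)$, or a single point. Letting $\epsilon\to0$ gives (1). Conversely, a chain for $f$ lifts to a chain for $H$ with errors only at resets.

Since $\rho$ is continuous and open, the condition on executions in part 1 is (1) with $\prec$ in place of $\dashv$. This proves part 1. By (1), $R(H)=\bigcup_{z\in R(f)}\gamma(z)$, which gives part 2. Finally $\omega(x)=\bigcup_{z\in\omega_f(\rho(x))}\gamma(z)$, and by (1) this is a terminal class whenever $\omega_f(\rho(x))$ is one. ∎

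## 5. Examples

**Example 1** (Genericity is needed). Let $\mathcal G$ be a circle and $f(\theta)=\theta+\frac12(1-\cos\theta)$. The associated hybrid system has one periodic execution, and every execution converges to it. Yet $R(f)=\mathcal G$, so $R(H)$ is an annulus.

**Example 2** (Noninvertibility persists). Let $f$ be a return map on a torus with $|\deg f|\ge2$. No nearby map is invertible, so [BC] does not apply. By Theorem 3, a generic nearby map for which the torus is a single chain class is topologically transitive and has dense periodic points.

## 6. Proofs of the main results

In §§6.1–6.4, fix $f$ satisfying Assumption 1 and a small $\eta>0$, which will control the size of the perturbation. Put
$$p=d+8,\qquad C_*=5+2(d+1)(8p+3),\qquad A=(3/\eta)^{C_*}.$$
Let $\lambda_0$ be a large constant depending only on $d$ and $A$. The conditions on it appear in §6.3. We will choose integers $\lambda_0\le\lambda_1\le\dots\le\lambda_{d+1}$, and we set $N_0=0$ and $N_a=\lambda_a^4$ for $a\ge1$.

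A *profile* is a list $\mathbf s=(s_1,\dots,s_q)$ of nonnegative numbers. For $j\in\mathbb Z$, write
$$\mathbf s[j]=\sum_{a:\,N_a\ge|j|}s_a,\qquad \mathbf s\langle j\rangle=\sum_{a:\,N_a\ge|j|}s_a/\lambda_a .$$

### 6.1. Spreading a jump over a tree of preimages

Let $z$ be $N$-regular. Its *tree* of depth $N$ has the finite set $f^{-k}(z)$ as generation $k$, for $0\le k\le N$. Nodes of different generations are regarded as distinct. A *branch* is a sequence $z=\nu_0,\dots,\nu_N$ with $f(\nu_j)=\nu_{j-1}$.

Let $E$ be a quotient of $T_zM$. For a node $\nu$ of generation $k$, the map $Df^k$ makes $E$ a quotient of $T_\nu M$. This gives a Euclidean norm $|\cdot|_\nu$ on $E$, with unit ball $B_\nu$. The tree is *$T$-tame* if, for $E=T_zM$, all these norms are within a factor $T$ of $|\cdot|_z$. The same then holds for every quotient.

Assumption 1 and compactness give the following uniform statement.

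> $(*)$ For every $N$ there are $m$, $T$ and a compact set $Z$ of $N$-regular points that meets every orbit segment of $m$ points. All trees of depth $N$ rooted in $Z$ are $T$-tame.

A *scheme* assigns to each node a weight $w_\nu>0$ and a compact convex symmetric set $K_\nu\subset E$. Given a branch, we say that $v\in E$ *spreads from $\nu_l$ with profile $\mathbf s$* if $v=\sum_{j=0}^N e_j$, where for all $j$
$$|e_j|_{\nu_j}\le \mathbf s\langle j-l\rangle\,w_{\nu_j},\qquad u_j:=\sum_{i\ge j}e_i-1_{j\le l}\,v\ \in\ \mathbf s[j-l]\,K_{\nu_j}.$$
In the linearized dynamics, moving each $\nu_j$ by $u_j$ replaces a jump $v$ at $\nu_l$ by the jumps $e_j$. Note that $u_0=0$.

**Lemma 1.** *One can choose $\lambda_1,\dots,\lambda_d$ so that the following holds for $0\le q\le d$. For every $N_q$-regular $z$ and every $q$-dimensional quotient $E$ of $T_zM$, the tree of depth $N_q$ carries a scheme such that:*

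- *(a) $w_z=1$, and $\lambda_1w_\nu B_\nu\subset K_\nu$ for all $\nu$.*
- *(b) Along every branch through $\nu$, each $v\in K_\nu$ spreads from $\nu$ with profile $(2,\dots,2)$, and each $v\in w_\nu B_\nu$ spreads with profile $(1/\lambda_1,\dots,1/\lambda_q)$.*
- *(c) If the tree is $T$-tame, then $w_\nu\le C_q(T)$ and $K_\nu\subset C_q(T)B_z$, with $C_q(T)$ independent of $z$ and $E$.*

*Proof.* The case $q=0$ is trivial. Assume the case $q-1$, and take $m,T,Z$ from $(*)$ for $N_{q-1}$. Below, $C$ denotes constants depending on these data but not on $\lambda=\lambda_q$. We take $\lambda\ge\max(\lambda_{q-1},\,m+N_{q-1},\,2C)$ and put $D=\lambda B_z$.

*Construction.* Divide generations $1,\dots,\lambda^4$ into $\lambda^3$ blocks of length $\lambda$. On each branch, call the first node of each block that lies in $Z$ a *start node*. Whether a node is a start node depends only on it and its ancestors. The subtrees of depth $N_{q-1}$ rooted at start nodes stay within their blocks and are pairwise disjoint.

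At a start node $\sigma$, let $V$ be a longest axis of the ellipsoid $D$ in the norm $|\cdot|_\sigma$. Write its half-length as $\lambda^2\theta$. Then
$$V\cap\lambda^2\theta B_\sigma\ \subset\ D\ \subset\ \lambda^2\theta B_\sigma .\tag{2}$$
Let $\pi:E\to E/V$ be the projection, and let $\iota:E/V\to E$ be the section orthogonal to $V$ for $|\cdot|_\sigma$. Induction gives a scheme $(\bar w,\bar K)$ for $E/V$ on the subtree at $\sigma$. On that subtree put
$$w_\nu=\theta\bar w_\nu,\qquad K_\nu=\theta\,\iota\bar K_\nu+D.$$
At all other nodes, including the root, put $K_\nu=D$ and let $w_\nu\le1$ be maximal with $w_\nu B_\nu\subset B_z$. Property (c) is immediate. By (2),
$$|u|_\sigma\le C\theta\quad\Longrightarrow\quad u-\iota\pi u\in D/(2\lambda).\tag{3}$$
In the subtree at $\sigma$, every $v\in w_\nu B_\nu$ has $|v|_\sigma\le C\theta$. So (3) and induction give (a) there, and (a) is clear at the other nodes.

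*Proof of (b).* Fix a branch with $\nu=\nu_l$, and write $v=v'+v''$ as follows.

- If $\nu$ lies in none of the subtrees, take $v'=0$.
- If $\nu$ lies in the subtree at $\sigma$, take $v'\in\theta\iota\bar K_\nu$ and $v''\in D$ for the first assertion, and $v''=0$ for the second.

In the subtree, spread $\pi v'$ by induction, and lift its jumps to vectors $e_j'\in E$ of the same norm $|\cdot|_{\nu_j}$. Put $e'_j=0$ elsewhere, or everywhere if $\nu$ is in no subtree. Let
$$u'_j=\sum_{i\ge j}e'_i-1_{j\le l}\,v',\qquad y=v'-\sum_je'_j\in V.$$
By tameness and (c), these vectors have $|\cdot|_\sigma$-norm at most $C\theta$. By (3), both $y$ and $u'_j-\iota\pi u'_j$ lie in $D/(2\lambda)$. The vectors $e_j'$ and $\iota\pi u'_j$ obey the bounds given by the first $q-1$ entries of the profile.

Let $s_q$ be $2$ for the first assertion and $1/\lambda$ for the second. Then $y+v''\in s_qD$. Obtain $e_j$ from $e_j'$ by adding $(y+v'')/\lambda^3$ at each of the $\lambda^3$ start nodes on the branch. By (2), the vector added at a start node $\sigma'$ has norm at most $s_qw_{\sigma'}/\lambda$. Finally, for some $c_j\in[0,1]$,
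$$u_j-\iota\pi u'_j=(u'_j-\iota\pi u'_j)+c_jy+(c_j-1_{j\le l})v''\ \in\ s_qD\ \subset\ s_qK_{\nu_j}.$$
This proves (b). ∎

### 6.2. Shortcuts in chains

We now transfer the schemes to $M$. Let $z$ be $N_d$-regular, and take the scheme for $E=T_zM$. Choose a ball $U_z$ about $z$ so small that each $f^{-k}(U_z)$, $k\le N_d$, is a disjoint union of sheets $U_\nu$ mapped diffeomorphically onto $U_z$. Using $Df^k$ and a chart, identify $T_xM$ with $E$ for $x\in U_\nu$. Shrink $U_z$ so that the Riemannian norm at $x$ is within a factor $2$ of $|\cdot|_\nu$.

Let $\varphi_z\ge0$ be Lipschitz with compact support in $U_z$. Each node gives a *piece* $b=(z,\nu)$. It consists of the number $w_b=w_\nu$, the sets $K_b(x)=K_\nu\subset T_xM$, and the function $\varphi_b$ equal to $\varphi_z\circ f^k$ on $U_\nu$ and to zero elsewhere. We work in one of two settings, and in both we write $N=N_{d+1}$.

**Local setting.** There is one root $z$, which is nonperiodic, and $\varphi_z(z)>0$. We take $\lambda_{d+1}=\lambda_d$, and $U_z$ so small that its closure is disjoint from its first $N^2$ images. All sheets are then disjoint.

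**Global setting.** Assumption 2 holds. Take $m,Z$ from $(*)$ for $N_d$, and let $\lambda_{d+1}=\max(\lambda_d,m)$. Let $P$ be the finite set of periodic points of period at most $N^2$. Put $\psi=\operatorname{dist}(\cdot,P)$, or $\psi=1$ if $P$ is empty. By Assumption 1, no critical point is eventually periodic, so the points of $f^{-1}(P)$ are $N_d$-regular.

Choose finitely many roots and take $\varphi_z=\chi_z\psi$, where the bump functions $\chi_z$ have positive sum on $Z\cup f^{-1}(P)$. Let $\varphi=\sum_z\varphi_z$ and $\Lambda=\max(1,\sup\|Df\|)$. For $0\le k\le m$, add a *filler piece* $b=k$ with
$$\varphi_b=\varphi\circ f^k,\qquad K_b(x)=\{v:|v|\le\Lambda^{-k}/\lambda_{d+1}\},\qquad w_b=\Lambda^{-k}/\lambda_{d+1}^2 .$$

In both settings, put
$$w(x)=\sum_b\varphi_b(x)w_b,\qquad K(x)=\sum_b\varphi_b(x)K_b(x),\qquad\Omega=\{w>0\}.$$
In the global setting, an orbit starting outside $P$ meets $(Z\cup f^{-1}(P))\setminus P$ within $m$ steps. Also $\psi\circ f=O(\psi)$, and $\varphi$ is comparable to $\psi$ near $P$. Hence $w$ is comparable to $\psi$, $\Omega=M\setminus P$, and $w\circ f=O(w)$. In this setting we consider only chains in $\Omega$.

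Let $d_K$ be the length distance on $\Omega$ for the norms with unit balls $K(x)$. We set $d_K=\infty$ between components, and whenever an argument is outside $\Omega$.

The set $K(x)$ is comparable to the ball of radius $w(x)$, and the $\varphi_b$ are Lipschitz. So on a ball of radius $s\,w(x)$ about $x$, both $w$ and $K$ vary by factors $1+o(1)$ as $s\to0$, uniformly in $x\in\Omega$. With Lemma 1(a), this gives
$$\operatorname{dist}(x,x')\le s\,w(x)\quad\Longrightarrow\quad d_K(x,x')\le(2+o(1))\,s/\lambda_1 .\tag{4}$$
For a chain, let $t_k$ be the jump at $x_k$ divided by $w(x_k)$, with $0/0=0$ and $t_0=0$.

**Lemma 2.** *There is $s_0>0$ such that every chain $x_0,\dots,x_n$ with all $t_k\le s_0$ has the following properties.*

*(a) If $i<k$ and $d_K(x_i,x_k)\le s_0$, then $k-i>N^2$.*

*(b) Let $N<i<k<n-N$, let $x_k\in\Omega$ and $s\le s_0$, and define $\mathbf s=(s_1,\dots,s_{d+1})$ in either of two cases:*

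- *a long shortcut: $d_K(x_i,x_k)\le s$, and $s_a=5s$;*
- *a short shortcut: $\operatorname{dist}(x_i,x_k)\le s\,w(x_k)$, and $s_a=5s/\lambda_a$.*

*Delete $x_{i+1},\dots,x_k$, and renumber so that $x_i$ has index $0$. The remaining points can be moved so that point $j$ moves a $d_K$-distance at most $\mathbf s[j]$, and its value of $t$ exceeds its value in the original chain by at most $\mathbf s\langle j\rangle$. Points outside $\Omega$ and the endpoints do not move.*

*Proof.* Here $o(1)$ tends to zero uniformly with $s_0$, and constants may depend on all data fixed so far. In the global setting, $w\circ f=O(w)$ gives
$$w(x_{j+1})=O(w(x_j)).\tag{5}$$

(a) Suppose that $k-i\le N^2$. In the local setting $\operatorname{dist}(f^{k-i}(x_i),x_i)=o(1)$, which contradicts the choice of $U_z$. In the global setting this distance is $O(s_0w(x_i))$, by (5). But the fixed points of $f^{k-i}$ are nondegenerate and lie in $P$, so the distance is at least a constant times $\psi(x_i)$.

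(b) Let $y_j$ be the remaining points, with $y_0=x_k$ in place of $x_i$. This replacement adds a vector $v$ to the jump at index $0$. In the long case $v\in(1+o(1))sK(y_0)$, and in the short case $|v|\le s\,w(y_0)$.

Discard the pieces with $\varphi_b(y_0)<\sqrt{s_0}\,w(y_0)$. This changes $K(y_0)$ and $w(y_0)$ by factors $1+o(1)$. So, for some $s'=(1+o(1))s$,
$$v=s'\sum_b\varphi_b(y_0)v_b,$$
where $v_b\in K_b(y_0)$ in the long case and $|v_b|\le w_b$ in the short case.

We spread each $v_b$. Suppose that $b=(z,\nu)$, with $\nu$ of generation $l$. The jumps are $o(1)$ and $\varphi_z$ has compact support in $U_z$, so $y_{l-N_d},\dots,y_l$ follow the sheets of a branch through $\nu$. Let $b_j$ be the piece of that branch in generation $l-j$. Lemma 1(b) gives vectors $u_{b,j}$ and $e_{b,j}$ at $y_j$.

If $b$ is the filler $l$, let $b_j$ be the filler $l-j$ for $0\le j\le l$. Taking derivatives along the $y_j$, put $u_{b,j}=-Df^jv_b$ for $0\le j<l$, and $e_{b,l}=Df^lv_b$. All vectors not mentioned are zero.

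In both cases $u_{b,j}=0$ at the last index where $b_j$ is defined. Wherever $b_j$ is defined,
$$u_{b,j}-Df\,u_{b,j-1}=e_{b,j}-1_{j=0}\,v_b+o(1)\tag{6}$$
and
$$\varphi_b(y_0)\le\varphi_{b_j}(y_j)+o(w(y_j)).\tag{7}$$
To see (7), note that $|\varphi_b(y_0)-\varphi_{b_j}(y_j)|$ is at most a constant times the sum of the intervening jumps. There are three cases.

- In the local setting, $w(y_j)=w_{b_j}\varphi_{b_j}(y_j)$. So $\varphi_{b_j}(y_j)$ changes by a factor $1+o(1)$ at each step.
- In the global setting with $j<0$, the jumps are $O(s_0w(y_j))$, by (5).
- In the global setting with $j>0$, they are $O(s_0w(y_0))=o(\varphi_b(y_0))$.

Put $u_j=s'\sum_b\varphi_b(y_0)u_{b,j}$, define $e_j$ likewise, and move $y_j$ to $\exp_{y_j}u_j$. Only pieces for which $b_j$ is defined contribute to $u_{j-1}$ and $u_j$. By (7), both vectors are $O(s\,w(y_j))$. By (6) and uniform continuity of $Df$, the new jump at $j$ is at most the original jump plus $|e_j|+o(s\,w(y_j))$. The value of $w$ changes by a factor $1+O(s)$, which changes $t$ by $o(s)$.

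Distinct pieces $b$ give distinct pieces $b_j$. Hence (7) and Lemma 1(b) give the asserted bounds with $4$ in place of $5$, up to terms $o(s)$ for $|j|\le N$. The factor $4$ allows for the comparison of norms and, by (4), for the move from $x_i$ to $x_k$. The fillers use only the entry $s_{d+1}$, and for their jumps we use $\varphi\le w$. The unused part of $s_{d+1}$ absorbs the terms $o(s)$. ∎

### 6.3. Selecting a sparse chain

Call a chain *sparse* if, whenever $x_c$ has a jump $\epsilon>0$, at most $C_*$ indices $k$ satisfy $\operatorname{dist}(x_k,x_c)\le A\epsilon$.

**Lemma 3.** *For all sufficiently small $\delta>0$, every chain with $\sum t_k^p\le\delta$ can be replaced by a sparse chain with the same endpoints and $\sum t_k^p\le4\delta$.*

*Proof.* In this proof $C$ depends only on $d$, and $\kappa\in(0,\frac12)$ is a constant depending only on $d$, fixed in Step 3.

**Step 1: labels and energy.** Label each point $x_k$ with *masses* $m_k^a\ge0$ of types $0\le a\le d+1$. Put $Q_k=(m_k^0)^{1/p}$, and define the *loads*
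$$(L_k^a)^p=\sum_je^{-|j-k|/N_a}\sum_{b\le a}m_j^b\quad(1\le a\le d+1),\qquad L_k=\sum_aL_k^a .$$
Note that $L_k^a$ is nondecreasing in $a$. The labels are *admissible* if
$$t_k\le Q_k\qquad\text{and}\qquad m_k^0\ge\sum_a\lambda_a^{-p}(L_k^a)^p\qquad\text{for all }k.\tag{8}$$

Failures of the second inequality are cheap to repair. Suppose that they sum to $e_0$, and raise each $m_k^0$ by the amount of its failure. The new failures sum to at most $e_0\sum_a3N_a\lambda_a^{-p}\le e_0/2$, for $\lambda_0$ large. Iterating restores the inequality and adds mass at most $2e_0$.

Let $\ell(x)$ be the fourth smallest of the numbers $d_K(x,x_k)+L_k$, counted with multiplicity. It is $\infty$ if fewer than four of them are finite. The function $\ell$ is $1$-Lipschitz for $d_K$. Define the *energy*
$$F=\sum_{k,a}m_k^a+\sum_k\big(Q_k-\ell(x_k)/\kappa\big)_+^p .$$

On the given chain, take $m_k^0=t_k^p$, set the other masses to zero, and repair. This gives admissible labels with $F\le4\delta$. Among all admissibly labeled chains with the given endpoints and $F\le4\delta$, **choose one with the fewest points**. We show that it is sparse. All its labels tend to zero with $\delta$, so Lemma 2 applies to every shortcut below.

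**Step 2: the cost of a shortcut.** Consider a shortcut from $i$ to $k$ with profile $\mathbf s$, and put
$$S_a=L_i^a+L_k^a,\qquad X_a=S_a+\max_bs_b .$$
Index the surviving points by $j$, as in Lemma 2. Their old labels satisfy
$$\sum_{|j|\le N_a}Q_j^p\le eS_a^p,\qquad (L_j^a)^p\le eS_a^p\quad(|j|\le N_a).\tag{9}$$
Each survivor keeps its masses, and we make four additions.

(i) For a deleted index $h$, let $\delta_h=\min(h-i,k-h)$. The numbers
$$T_a=\sum_{i<h\le k}e^{-\delta_h/N_a}\sum_{b\le a}m_h^b\qquad(1\le a\le d+1)$$
are nondecreasing in $a$. Add mass $T_a-T_{a-1}$ of type $a$ at $j=0$, where $T_0=0$. Then no survivor's load has decreased, and $(L_j^a)^p$ has increased by at most $e^{-|j|/N_a}S_a^p$. The total mass has fallen by at least
$$\Gamma=\tfrac12\sum_{i+N\le h\le k-N}\ \sum_a m_h^a .$$

(ii) Raise $Q_j$ by $\mathbf s\langle j\rangle$, so that again $t_j\le Q_j$. Since $(3N_a)^{1/p}\le\lambda_a$, the sequence $\mathbf s\langle j\rangle$ has $\ell^p$ norm at most $C\max_bs_b$. By (9) and Hölder's inequality, the added mass is at most
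$$p\sum_a\frac{s_a}{\lambda_a}\sum_{|j|\le N_a}(Q_j+\mathbf s\langle j\rangle)^{p-1}\le C\sum_as_aX_a^{p-1}.$$

(iii) For each $a\geq1$, add mass $Cs_aX_a^{p-1}$ of type $a$ at $j=0$. By (9), a suitable $C$ makes $L_j^a$ exceed its old value by at least $s_a$ whenever $|j|\le N_a$.

(iv) Repair (8). The failures sum to at most $\sum_a3N_a\lambda_a^{-p}S_a^p$ plus half the mass added in (ii) and (iii).

By (iii), each survivor's load $L_j$ has grown by at least the distance it has moved. Hence the new function $\ell'$ satisfies $\ell'\ge\ell$ everywhere. By convexity, raising $m_j^0$ raises $(Q_j-\text{const})_+^p$ by at most the same amount. Altogether,
$$F'-F\le-\Gamma+\Delta+C\sum_a\big(s_aX_a^{p-1}+\lambda_a^{-4}X_a^p\big).\tag{10}$$
Here $\Delta$ is the change in the second sum in $F$, computed with the new positions and $\ell'$ but with the old values $Q_j$. By minimality, the right side of (10) is positive for every shortcut.

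**Step 3: $\ell(x_c)\ge\kappa Q_c/2$ for every $c$.** Suppose that this fails for some $c$, and put $R=\kappa Q_c$. At least four indices $k$ satisfy
$$d_K(x_c,x_k)+L_k<R.\tag{11}$$
By Lemma 2(a), at most two of them are within $N$ of an end of the chain. Take the long shortcut from the first to the last of the others, with $s=2R$. Then $S_a\le2R$ and $X_a\le12R$.

The term of $F$ belonging to $c$ in the second sum was at least $(Q_c/2)^p$. It disappears if $c$ is deleted. If $c$ survives, it is more than $N$ steps from the shortcut, since otherwise $L_i$ or $L_k$ would be at least $e^{-1/p}Q_c>R$. So $x_c$ does not move. At most three survivors satisfy (11), because its left side does not decrease. Thus $\ell'(x_c)\ge R$, and the term vanishes in this case too.

The terms of unmoved points do not increase. Those of moved points sum to at most $eS_{d+1}^p$, by (9). So the right side of (10) is at most $C\kappa^pQ_c^p-(Q_c/2)^p$. We fix $\kappa$ so that this is negative, a contradiction.

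**Step 4: sparseness.** Let $t_c>0$, and let $I$ be the set of indices $k$ with
$$\operatorname{dist}(x_k,x_c)\le AQ_cw(x_c).$$
It suffices to show that $|I|\le C_*$. Put $\ell=\ell(x_c)$. If $\ell=\infty$, then $|I|\le3$. Otherwise, Step 3 and (4) give $d_K(x_c,x_k)\le\ell/2$ for $k\in I$, once $\lambda_0$ is large. Applying Step 3 at $k$, and then (8), gives
$$L_k^a\le\lambda_aQ_k\le4\lambda_a\ell/\kappa\qquad(k\in I).\tag{12}$$

Remove from $I$ the indices with $L_k<\ell/2$. By the definition of $\ell$ there are at most three. Remove also those within $N$ of an end, of which there are at most two. For each remaining $k$, put
$$\gamma_k=\max_a\lambda_a^{-1/2}(\ell+L_k^a)^p,$$
and choose $a$ attaining the maximum. By (12), $\lambda_a^{-1/2}\le\gamma_k/\ell^p\le\lambda_a^{2p}$. Assign to $k$ the pair
$$\big(a,\ \lfloor4\log_{\lambda_a}(\gamma_k/\ell^p)\rfloor\big).$$
There are at most $(d+1)(8p+3)$ such pairs. So if $|I|>C_*$, three remaining indices $i<h<k$ have the same pair. Since $L_h\ge\ell/2$,
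$$\gamma_i,\gamma_k\le\lambda_a^{1/4}\gamma_h\le\lambda_0^{-1/4}(3L_h)^p.\tag{13}$$

Take the short shortcut from $i$ to $k$, with $s=3AQ_c\le6A\ell/\kappa$. For $\lambda_0$ large, all $s_a\le\ell$. The Lipschitz property of $\ell(\cdot)$, Hölder's inequality and (9) give
$$\Delta\le\frac p\kappa\sum_as_a\sum_{|j|\le N_a}Q_j^{p-1}\le C\sum_as_a\lambda_a^{1/2}S_a^{p-1}.$$
Let $C'$ denote constants depending only on $d$ and $A$. By (13), the right side of (10) is at most
$$-\Gamma+C'\sum_a\lambda_a^{-1/2}(\ell+S_a)^p\ \le\ -\Gamma+C'(\gamma_i+\gamma_k)\ \le\ -\Gamma+C'\lambda_0^{-1/4}L_h^p .\tag{14}$$

It remains to bound $\Gamma$ from below. By Lemma 2(a), $h-i$ and $k-h$ exceed $N^2$. Splitting the sum that defines $L_h^{d+1}$ at $i+N$ and $k-N$ gives
$$(L_h^{d+1})^p\le2\Gamma+e^{2-N}\big((L_i^{d+1})^p+(L_k^{d+1})^p\big).$$
We have $L_h^{d+1}\ge L_h/(d+1)\ge\ell/(2d+2)$ and $N=\lambda_{d+1}^4$. By (12), the last term is therefore at most half the left side, for $\lambda_0$ large. Hence
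$$\Gamma\ge\tfrac14\big(L_h/(d+1)\big)^p.$$
For $\lambda_0$ large this makes (14) negative, a contradiction.

Every condition imposed on $\lambda_0$ involves only $d$ and $A$, as required. ∎

### 6.4. Realizing a sparse chain

**Lemma 4.** *Let $x_0,\dots,x_n$ be a sparse chain with sufficiently small jumps $\epsilon_k$. There is a diffeomorphism $h$, at $C^1$ distance at most $C(M)\eta$ from the identity, such that $(h\circ f)^{n'}(x_0)=x_n$ for some $n'\ge1$. It is supported in the union of the closed balls $B(x_k,A\epsilon_k)$ with $\epsilon_k>0$.*

*Proof.* We partition $\{1,\dots,n\}$ into clusters. Each cluster carries a closed ball that contains $f(x_{k-1})$ and $x_k$ for all its members $k$. Start with singletons and the balls $B(x_k,\epsilon_k)$, allowing radius zero.

Whenever two balls meet after enlargement by the factor $1/\eta$, merge their clusters. The new ball is the larger of the two, enlarged by the factor $3/\eta$.

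By induction, a cluster of positive radius has $q\le C_*$ members, is centered at some $x_k$, and has radius at most $(3/\eta)^{q-1}\epsilon_k$. Indeed, a merger produces a radius at most $(3/\eta)^{C_*}\epsilon_k=A\epsilon_k$, and sparseness then bounds the number of members. When the process stops, the enlarged balls are disjoint.

Let $k$ be the last member of the cluster of $1$, and require $h(f(x_0))=x_k$. Continue in the same way from the index $k+1$ until $n$ is reached. Each cluster is used at most once. In each used ball we must move one point to another. A diffeomorphism supported in the enlarged ball and $C(M)\eta$-close to the identity does this. ∎

### 6.5. Genericity of the assumptions

**Lemma 5.** *Assumptions 1 and 2 hold on a residual subset of $C^1(M,M)$.*

*Proof.* For Assumption 2 this is the Kupka–Smale theorem for endomorphisms [Sh].

For fixed $N$, the maps with a forward orbit containing no $N$-regular point form a closed set, by compactness of $M$. It therefore suffices to show that Assumption 1 holds on a dense set.

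Consider $k$ distinct points. Require that $i$ specified ones map to specified points of the collection, and that $c$ specified ones be critical. These conditions define a finite union of submanifolds of codimension at least $di+c$ in the $k$-fold multijet space. By the multijet transversality theorem [GG, Ch. II, §4], a generic smooth map has no such configuration when $di+c>dk$. This has two consequences for such a map.

- No critical point has a finite forward orbit. Otherwise that orbit would be a configuration with $i=k$ and $c=1$.
- No $d+1$ distinct critical points have a common iterate. Otherwise their orbits up to that iterate would give $i=k-1$ and $c=d+1$.

Suppose that the orbit of $x$ contains no $N$-regular point. By the second property, at most $d$ critical points have orbits that meet it. It is therefore contained in the first $N$ images of these points, and is finite. This contradicts the first property. ∎

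### 6.6. Proofs of Theorems 1, 2 and 3

*Proof of Theorem 1.* Choose $\eta$ so that the maps $h\circ f$ of Lemma 4 lie in $\mathcal U$. The integer in the statement is $N_d$. Use the local setting with $U_z\subset U$.

The hypothesis gives a chain from $x$ to $y$ with at most one nonzero jump, which lies inside $V$. Since $w(z)>0$, the sum $\sum t_k^p$ tends to zero as $V$ shrinks. Lemmas 3 and 4 give $g=h\circ f$. The function $w$ is Lipschitz and the $t_k$ are small, so $h$ is supported in $\Omega\subset\bigcup_{k=0}^{N_d}f^{-k}(U)$. ∎

*Proof of Theorem 2.* Fix a small $\eta$ and use the global setting. If $x=y\in P$, there is nothing to prove. Otherwise, choose a neighborhood $U$ of $P$ so small that:

- the shadowing lemma for the hyperbolic set $P$ applies in $U$;
- $f$ is a local diffeomorphism near $f^{-1}(\overline U)$;
- $x\notin\overline U$, if $x=y$.

Given a small $\epsilon>0$, take a chain from $x$ to $y$ whose jumps are much smaller than $\epsilon$. Replace each maximal run in $U$ by an $\epsilon$-close orbit segment. Since $f$ is a local diffeomorphism there, we can choose the segment to avoid $P$. If the run has a predecessor, move that predecessor by $O(\epsilon)$ to a preimage of the segment's first point. If $x=y$ and the first point has moved, move the last point to the same place.

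The new chain avoids $P$ and has jumps $O(\epsilon)$. Its nonzero jumps occur in a compact set $W\subset\Omega$ independent of $\epsilon$. Its endpoints $x',y'$ are $O(\epsilon)$-close to $x,y$, and they coincide if $x=y$.

Partition $W$ into $O(\epsilon^{-d})$ cells of diameter at most $\epsilon$. Proceeding along the chain from index $1$, replace each visit to a cell by the last visit to that cell, and delete the points in between. The jumps remain $O(\epsilon)$, and at most $O(\epsilon^{-d})$ of them are nonzero. Since $w$ is bounded below on $W$,
$$\sum t_k^p=O(\epsilon^{p-d})\longrightarrow0 .$$

Lemmas 3 and 4 now give $h$ with $(h\circ f)^n(x')=y'$ for some $n\ge1$. Choose a diffeomorphism $\xi$ with $\xi(x')=x$ and $\xi(y')=y$ that tends to the identity in $C^1$ as $\epsilon\to0$. Then $g=\xi\circ h\circ f\circ\xi^{-1}$ satisfies $g^n(x)=y$, and it is as close to $f$ as we wish. ∎

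*Proof of Theorem 3.* Let $U,V$ range over a countable base of $M$. The sets
$$\mathcal O_{U,V}=\{g: g^n(U)\cap V\ne\varnothing\text{ for some }n\ge1\},$$
$$\mathcal O_U=\{g: g\text{ has a hyperbolic periodic point in }U\}$$
are open, so their boundaries are nowhere dense. Having a noncritical point in $U$ is an open and dense condition. By Lemma 5, a generic $f$ therefore satisfies Assumptions 1 and 2, avoids all these boundaries, and has a nowhere dense critical set. Fix such an $f$.

1. Let $x\dashv y$, with $x\in U$ and $y\in V$. By Theorem 2, $f$ lies in the closure of $\mathcal O_{U,V}$, hence in $\mathcal O_{U,V}$. Thus $x\prec y$.

2. Let $x\in R(f)\cap U$. Theorem 2 makes $x$ periodic by a small perturbation, and a further small change of the derivative makes it hyperbolic. Hence $f\in\mathcal O_U$. The reverse inclusion holds because $R(f)$ is closed.

3. The map $x\mapsto O(x)=\overline{\{f^n(x):n\ge1\}}$ is lower semicontinuous, so it is continuous on a residual set. At a continuity point, part 1 gives $\{y:x\dashv y\}=O(x)$. Since the critical set is nowhere dense, preimages of residual sets are residual. So for generic $x$, every $f^k(x)$ is a continuity point.

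   Let $y\in\omega(x)$ and $y\dashv z$. Then $f^k(x)\dashv z$ for all $k$, so $z\in\bigcap_kO(f^k(x))=\omega(x)$. Since $\omega(x)$ always lies in a single chain class, it is a terminal class. ∎

## 7. Conclusion

For generic $C^1$ maps, and for the generic hybrid systems of §4, the errors permitted in Conley's chains create no spurious recurrence. The decomposition of [KGK] for these systems can be read from true executions, and its recurrent part is the closure of the periodic ones.

We have not proved a connecting lemma for maps that violate Assumption 1, such as maps whose rank is everywhere deficient. Theorem 4 does not cover grazing, modes of different dimensions, or executions that stop reaching the guard. The perturbations are small in the $C^1$ topology, and we make no claim in higher regularity.
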